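\documentclass[]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{titlesec}

\titleformat{\subsection}[runin]
{\normalfont\normalsize\bfseries}{\thesubsection}{.5em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{precise}{Theorem 1$'$}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\title{Ball quotients birational to abelian surfaces\\ and Dunkl connections}
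\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the torsion-free lattices in \(PU(2,1)\) whose ball quotient is birational to an abelian surface. Up to isogeny the only examples are those of Hirzebruch and Holzapfel, so all such lattices are arithmetic. The proof continues an invariant Hermitian form analytically along a family of Dunkl connections on \(\C^2\).
\end{abstract}

\section{Introduction}

A smooth quotient of the unit ball \(\B\subset\C^2\) by a lattice is of log general type, but its compactification can have smaller Kodaira dimension. Hirzebruch \cite{Hir} found an example that is birational to an abelian surface. It is obtained by blowing up the common point of four elliptic curves and removing their strict transforms. Holzapfel identified it as a Picard modular surface of the Eisenstein numbers \cite{Hol86}, and he found a second example over the Gaussian numbers \cite{Hol04}. These two surfaces and their relatives have become a main source of explicit non-compact complex hyperbolic surfaces, see \cite{DCS17, DCS18}.

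Holzapfel \cite{Hol04} also reduced the search for further examples to a question in incidence geometry. An arrangement of elliptic curves on an abelian surface gives a ball quotient exactly when its singular points have mean multiplicity \(4\), and the surface is then isogenous to a square \(E\times E\). This left open the problem of finding all solutions. \emph{Which curves \(E\) and which arrangements occur, and must the lattice be arithmetic?} Di Cerbo and Stover \cite{DCS18} gave the answer for Euler number one, as part of their classification of the toroidal compactifications of minimal volume. The same arrangements are the extremal cases in Roulleau's bound for the Harbourne index of elliptic arrangements \cite{Rou}. We know of no earlier classification without a bound on the volume.

Here we solve this problem. The idea comes from the work of de Borbon and Panov \cite{dBP} on Dunkl connections on \(\C^2\). They observe that a flat Hermitian form persists along an analytic family of connections. This lets one move it from the parameters where it is given to parameters where it meets an obstruction, and they conclude that a general Dunkl connection with poles on four lines has no such form. We use this scarcity as a rigidity principle. A ball quotient produces a family of Dunkl connections with flat Hermitian forms at each singular point of the arrangement, and only two configurations of four lines admit such a family.

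\subsection{Main result.}
Let \(\xi=e^{i\pi/3}\). We consider two periodic arrangements of affine lines in \(\C^2\):
\begin{align*}
\HH_E:&\quad x\in\Z[\xi],\quad y\in\Z[\xi],\quad x+y\in\Z[\xi],\quad x+\xi y\in\Z[\xi];\\
\HH_G:&\quad x\in\Z[i],\quad y\in\Z[i],\quad x\pm y\in(1+i)\Z[i],\quad x\pm iy\in 1+(1+i)\Z[i].
\end{align*}
The translations that preserve them form the lattices
\[
\Lambda_E=\Z[\xi]^2,\qquad \Lambda_G=\{(x,y)\in\Z[i]^2 : x+y\in(1+i)\Z[i]\}.
\]
In \(\C^2/\Lambda_E\) we get \(4\) elliptic curves with one singular point, and in \(\C^2/\Lambda_G\) we get \(6\) elliptic curves with three singular points. All these points are quadruple. Blow them up, remove the strict transforms of the curves, and call the resulting surfaces \(Y_E\) and \(Y_G\). Both are ball quotients by Theorem \ref{thm:holz}, and \(Y_E\) is Hirzebruch's example.

\begin{theorem}\label{thm:main}
Let \(\Gamma\subset PU(2,1)\) be a torsion-free lattice such that \(\B/\Gamma\) is birational to an abelian surface \(A\). Then \(\B/\Gamma\) is the unramified cover of \(Y_E\) or \(Y_G\) induced by an isogeny from \(A\) to \(\C^2/\Lambda_E\) or \(\C^2/\Lambda_G\).

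In particular, \(A\) is isogenous to the square of \(\C/\Z[\xi]\) or of \(\C/\Z[i]\), and \(\Gamma\) is commensurable with the Picard modular group of \(\Q(\sqrt{-3})\) or of \(\Q(i)\).
\end{theorem}

\begin{remark}
The arithmeticity statement extends to bielliptic surfaces. The theorem also determines all arrangements of elliptic curves on abelian surfaces that have no double or triple points. Both consequences are in Section \ref{sec:extension}.
\end{remark}

\begin{remark}
The picture changes if one allows orbifold weights. Deraux \cite{Der} has obtained non-arithmetic lattices from elliptic curves on an abelian surface with complex multiplication by \(\Q(\sqrt{-2})\). We do not treat lattices with torsion.
\end{remark}

\begin{proof}[Sketch proof of Theorem \ref{thm:main}]
The cusps give an arrangement \(D\subset A\) of elliptic curves. The complement \(A\setminus D\) carries two flat projective structures, one from the torus and one from the ball. Their difference is a tensor \(\Pi\) with simple poles along \(D\). We show that all singular points of \(D\) are quadruple, and that at each of them the polar part of \(\Pi\) is that of a Dunkl connection. The Dunkl inner product is the same at all the points.

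It turns out that \(t\Pi\) is a flat projective structure for every \(t\). The rigidity of \(\Gamma\) forces the local Dunkl connections with residue traces \(t\) to preserve Hermitian forms for real \(t\) near \(1\). We continue these forms analytically to \(t=0\), where there is an explicit obstruction. It vanishes only if the four tangent directions form a square or a regular tetrahedron in \(\mathbb{CP}^1=S^2\). The directions of all the curves then form a tetrahedron or an octahedron, and each case leads to a single arrangement.
\end{proof}

\subsection{Outline.}
Section \ref{sec:four} concerns four lines in \(\C^2\) and is independent of the rest. It carries out the analytic continuation and computes the obstruction (Proposition \ref{prop:four}).

In Section \ref{sec:poles} we determine the tensor \(\Pi\) and find the Dunkl inner product (Proposition \ref{prop:dunkl}).

In Section \ref{sec:family} we study the family \(t\Pi\) and produce the flat Hermitian forms (Proposition \ref{prop:herm}).

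In Section \ref{sec:proof} we restate Theorem \ref{thm:main} in terms of arrangements and finish its proof. The results that we quote on projective structures and ball quotients are listed in Appendix \ref{sec:app}.

\section{Flat Hermitian forms for four lines}\label{sec:four}

Equip \(\C^2\) with a positive definite Hermitian inner product. Let \(L_1,\dots,L_4\) be distinct lines through the origin, defined by linear forms \(\ell_j\) of unit norm. Let \(P_j\) be the orthogonal projection to \(L_j^\perp\). We assume that
\begin{equation}\label{eq:balanced}
P_1+P_2+P_3+P_4=2\Id .
\end{equation}
In the language of \cite{dBP}, we have a Dunkl inner product for equal weights. The Dunkl connections of \cite{CHL} are then
\begin{equation}\label{eq:family}
\nabla_t=d-t\,\Omega,\qquad \Omega=\sum_j P_j\frac{d\ell_j}{\ell_j}.
\end{equation}
They are flat and torsion free.

Identify the trace-free Hermitian matrices with \(\R^3\) in such a way that \(\bx_j=2P_j-\Id\) is a unit vector. Equation \eqref{eq:balanced} says that \(\sum_j\bx_j=0\). If \(v_j\in L_j\) is a unit vector then
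\begin{equation}\label{eq:chord}
|\ell_k(v_j)|^2=\tfrac12(1-\bx_j\cdot\bx_k).
\end{equation}
Our aim in this section is the following.

\begin{proposition}\label{prop:four}
Suppose that \(\nabla_t\) preserves a non-zero Hermitian form for all \(t\) in a non-empty open interval of \(\R\). Then \(\bx_1,\dots,\bx_4\) are the vertices of a square inscribed in a great circle, or of a regular tetrahedron.
\end{proposition}

\subsection{Analytic continuation.}
The next lemma is the persistence principle of \cite[Section 5.2]{dBP}, in a form that keeps track of the dependence on \(t\).

\begin{lemma}\label{lem:continue}
Under the hypothesis of Proposition \ref{prop:four} there are Hermitian forms \(h_t\) on the complement of the lines, defined and analytic for real \(t\) near \(0\), such that \(\nabla_th_t=0\) and \(h_0\neq0\).
\end{lemma}

\begin{proof}
Fix a base point and finitely many generators of the fundamental group. The Hermitian forms at the base point that are fixed by the holonomy of \(\nabla_t\) are the kernel of a real matrix with \(4\) columns. Its entries are analytic functions of \(t\in\R\). Its \(4\times4\) minors vanish on an interval, hence identically. So the matrix has a non-zero kernel over the field of convergent Laurent series at \(t=0\). Multiply a non-zero vector of this kernel by the power of \(t\) that makes it regular and non-zero at \(0\), and extend it by parallel transport.
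\end{proof}

\subsection{The obstruction at \(t=0\).}
We now expand \(h_t\) to second order.

\begin{lemma}\label{lem:log}
Under the hypothesis of Proposition \ref{prop:four} there is a vector \(\mathbf b\in\R^3\) such that, for every \(j\),
\begin{equation}\label{eq:log}
\mathbf b-\sum_{k\neq j}\log\Big(\frac{1-\bx_j\cdot\bx_k}{2}\Big)\,\bx_k\ \in\ \R\,\bx_j .
\end{equation}
\end{lemma}

\begin{proof}
Write \(h_t=\sum_n t^nh^{(n)}\). The coefficients are single-valued functions with values in Hermitian matrices. The equation \(\nabla_th_t=0\) says that \(h^{(0)}\) is constant and that
\begin{equation}\label{eq:rec}
dh^{(n+1)}=-h^{(n)}\Omega-\Omega^*h^{(n)}.
\end{equation}
The right hand side must have zero integral over every loop. For \(n=0\) and a small loop around \(L_j\) this gives \([h^{(0)},P_j]=0\). Hence \(h^{(0)}\) is a non-zero scalar, and we can take \(h^{(0)}=\Id\). Then
\[
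h^{(1)}=W-\sum_kP_k\log|\ell_k|^2
\]
for a constant Hermitian matrix \(W\).

Consider the circle \(v_j+re^{i\theta}n_j\), where \(n_j\) is a unit normal to \(L_j\). On this circle \(\Omega=(iP_j+O(r))\,d\theta\) and \(h^{(1)}=W_j-P_j\log r^2+O(r)\), where
\[
W_j=W-\sum_{k\neq j}P_k\log|\ell_k(v_j)|^2 .
\]
The integral of \eqref{eq:rec} for \(n=1\) is therefore \(-2\pi i\,[W_j,P_j]+O(r\log r)\). It follows that \([W_j,P_j]=0\), so the trace-free part of \(W_j\) is a multiple of \(\bx_j\). By \eqref{eq:chord} this is \eqref{eq:log}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:four}.}
As in \cite{dBP}, the Klein four-group symmetry of four points is useful. Since \(\sum_j\bx_j=0\), the three vectors \((\bx_1+\bx_{k+1})/2\), \(k=1,2,3\), are mutually orthogonal and add up to \(\bx_1\). So there is an orthonormal basis in which \(\bx_1,\dots,\bx_4\) are
\[
(\alpha_1,\alpha_2,\alpha_3),\quad(\alpha_1,-\alpha_2,-\alpha_3),\quad(-\alpha_1,\alpha_2,-\alpha_3),\quad(-\alpha_1,-\alpha_2,\alpha_3).
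\]
At least two of the \(\alpha_k\) are non-zero, because the points are distinct.

The vectors \(\mathbf b\) that satisfy \eqref{eq:log} for all \(j\) form a non-empty affine subspace. It is invariant under the half-turns about the coordinate axes. Averaging over them shows that it contains \(0\).

Put \(\lambda_k=\log(1-\alpha_k^2)\). For \(j=1\) and \(\mathbf b=0\), Equation \eqref{eq:log} says that the vector with coordinates \(\alpha_k(2\lambda_k-\lambda_1-\lambda_2-\lambda_3)\) is a multiple of \((\alpha_1,\alpha_2,\alpha_3)\). Thus the non-zero numbers among the \(\alpha_k^2\) are all equal. If there are two of them we have a square, and if there are three we have a regular tetrahedron. \qed

\section{The projective structure of the ball quotient}\label{sec:poles}

From now on \(Y=\B/\Gamma\) is as in Theorem \ref{thm:main} and \(A=\C^2/\Lambda\). In this section we compare the projective structures of \(Y\) and \(A\), and the outcome is Proposition \ref{prop:dunkl}. We use the notation of Appendix \ref{sec:appproj}. In particular, \([S]\) is the trace-free part of a symmetric bilinear map \(S:\C^2\times\C^2\to\C^2\).

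\subsection{The arrangement.}
For neat lattices the next lemma is in \cite{Hol04}. We include the proof to cover all torsion-free ones.

\begin{lemma}\label{lem:arr}
There is a union \(D=\bigcup_jE_j\subset A\) of elliptic curves with the following properties.
\begin{itemize}
\item[(i)] The blow-up \(X\) of \(A\) at the singular points of \(D\) is the toroidal compactification of \(Y\), and its boundary is the strict transform of \(D\).
\item[(ii)] The number \(s\) of singular points is positive, and their multiplicities \(m_p\) satisfy \(\sum_pm_p=4s\).
\end{itemize}
\end{lemma}

\begin{proof}
Take the compactification of Appendix \ref{sec:appball} and contract \((-1)\)-curves in the boundary for as long as there are any. Call the result \(X\). No connected component of the boundary becomes a point, because the cusp subgroups of \(\Gamma\) are infinite.

Since \(A\) contains no rational curves, the birational map \(X\to A\) is a morphism and contracts all rational curves. It maps the elliptic boundary curves isomorphically to translates \(E_j\) of elliptic subgroups. Any two of these are disjoint or transverse. The boundary curves are disjoint, so \(X\to A\) factors through the blow-up \(A'\) at the singular points of \(D=\bigcup_jE_j\).

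Suppose that \(X\neq A'\), and let \(C\) be the exceptional curve of the last blow-up in \(X\to A'\). It is a \((-1)\)-curve, so it is not in the boundary. The exceptional curves of \(X\to A\) and the elliptic boundary curves together form a normal crossing divisor that contains the boundary. The curve \(C\) meets the rest of this divisor in at most two points. Thus \(Y\) contains a copy of \(\C^*\), which is impossible. So \(X=A'\). The exceptional curves of \(A'\to A\) meet the elliptic components of the boundary, and so they do not belong to the boundary. This proves (i).

Let \(B\) be the boundary. We have \(e(Y)=s\) and \((K_X+B)^2=-s+\sum_pm_p\). Now (ii) follows from Equation \eqref{eq:prop}.
\end{proof}

We write \(C_p\subset X\) for the exceptional curve over \(p\), and \(j\sim p\) if \(p\in E_j\). For each \(j\) we choose a linear form \(\ell_j\) whose kernel is the direction of \(E_j\).

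\subsection{Poles.}
The open set \(A\setminus D\subset Y\) inherits a flat projective structure from the ball. In the linear coordinates of \(A\) it is given by a trace-free holomorphic tensor \(\Pi\).

Near a point of the boundary there are coordinates \((z,q)\) on \(X\) such that the boundary is \(\{q=0\}\) and \((z,\log q)\) is a projective chart. The connection with affine coordinates \((z,\log q)\) is \(d-\p_q\otimes dq^2/q\). So, near a smooth point \(o\) of \(D\) that lies on \(E_j\),
\begin{equation}\label{eq:pole}
\Pi=\frac{[\,n_j\otimes\ell_j^2\,]}{\ell_j-\ell_j(o)}+\text{holomorphic}.
\end{equation}
Here \(n_j\) is a holomorphic vector field along \(E_j\), defined away from the singular points of \(D\). It is tangent to the curves \(\{z=\mathrm{const}\}\) and satisfies \(\ell_j(n_j)=1\). We put \(R_j=n_j\otimes\ell_j\), which is an idempotent of rank one.

The first step of the next proof is a version of the relative proportionality of Hirzebruch and H\"ofer \cite{BHH}.

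\begin{lemma}\label{lem:local}
If \(m_p\leq4\) then \(C_p\cap Y\) is totally geodesic, the fields \(n_j\) with \(j\sim p\) extend holomorphically over \(p\), and \(\sum_{j\sim p}R_j(p)=2\Id\).
\end{lemma}

\begin{proof}
The second fundamental form of \(C_p\cap Y\) is a section of \(K_{C_p}^2\otimes N_{C_p}\). Near a boundary point \(C_p\) is a graph \(z=f(q)\), and this section is \((q\p_q)^2f\cdot(dq/q)^2\otimes\p_z\). It has at most a simple pole at \(q=0\). So it is a holomorphic section of a line bundle of degree \(-4-1+m_p<0\), and it vanishes. Therefore \(C_p\cap Y\) is totally geodesic and \(f\) is constant.

Take linear coordinates \((x,y)\) centred at \(p\) with \(\ell_j=y\), and coordinates \((x,u)\) on \(X\) with \(y=xu\). Along \(\{u=0\}\) the curves \(\{z=\mathrm{const}\}\) have direction \(\p_u+\alpha(x)\p_x\) for a holomorphic function \(\alpha\). We have \(\alpha(0)=0\), because \(C_p=\{x=0\}\) is one of these curves. Hence \(n_j=\p_y+(\alpha(x)/x)\p_x\) is holomorphic at \(p\).

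By Equation \eqref{eq:pole} and Hartogs' theorem, near \(p\) we have
\[
\Pi=[S]+S',\qquad S=\sum_{k\sim p}\frac{n_k(p)\otimes\ell_k^2}{\ell_k},
\]
where the coefficients of \(S'\) are holomorphic functions of \((x,u)\) near every point of \(C_p\cap Y\) in our chart. We rewrite the geodesic equation \eqref{eq:ode} in terms of \(u(x)\). Put \(Z=\sum_{k\sim p}R_k(p)\) and \(\hat e=(1,u)\). Then \((1,y')=\hat e+xu'\p_y\) and \(S(\hat e,\cdot)=Z/x\), and we obtain
\[
xu''+2u'=\frac{\det(\hat e,Z\hat e)}{x}+u'\big(2\det(\hat e,Z\p_y)+\det(\p_y,Z\hat e)\big)+g(u)+O(x).
\]
The term \(g(u)\) comes from \(S'\) and does not involve \(u'\).

The projective structure is regular along \(C_p\cap Y\), so \(u''\) is a polynomial in \(u'\) with holomorphic coefficients there. The term in \(1/x\) shows that \(\det(\hat e,Z\hat e)\equiv0\), so \(Z=c\Id\) for some \(c\). The coefficient of \(u'\) on the right is then \(c\), and therefore \(c=2\).
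\end{proof}

\begin{corollary}\label{cor:quad}
All singular points of \(D\) are quadruple, and every \(n_j\) is constant.
\end{corollary}

\begin{proof}
Taking traces in Lemma \ref{lem:local} shows that \(m_p\leq4\) implies \(m_p=4\). So all \(m_p\geq4\), and equality holds by Lemma \ref{lem:arr} (ii). Each \(n_j\) is then a holomorphic map from the compact curve \(E_j\) to \(\C^2\).
\end{proof}

\subsection{The Dunkl inner product.}
The image \(\ell_j(\Lambda)\) is a lattice in \(\C\), and we denote its covolume by \(\nu_j\). The preimage of \(E_j\) in \(\C^2\) is the set where \(\ell_j\) lies in a certain coset of this lattice. Let \(\zeta_j\) be the translate of the Weierstrass zeta function that has its poles on this coset. The Hermitian form
\[
H=\sum_j|\ell_j|^2/\nu_j
\]
is positive definite, because the curves are not all parallel. We use it to associate to each \(E_j\) a projection \(P_j\) and a point \(\bx_j\in S^2\), as in Section \ref{sec:four}.

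\begin{proposition}\label{prop:dunkl}
The following hold.
\begin{itemize}
\item[(i)] On \(\C^2\), the difference \(\Pi-\sum_j[n_j\otimes\ell_j^2]\,\zeta_j(\ell_j)\) is a polynomial of degree at most one.
\item[(ii)] \(R_j=P_j\) for all \(j\). In particular, \(\sum_{j\sim p}P_j=2\Id\) at every singular point \(p\).
\item[(iii)] The points \(\bx_j\) do not all lie on a great circle.
\end{itemize}
\end{proposition}

\begin{proof}
By Legendre's relation there are constants \(\beta_j\) for which the functions \(Z_j(w)=\zeta_j(w)-\beta_jw-\pi\bar w/\nu_j\) are doubly periodic. By Equation \eqref{eq:pole}, Corollary \ref{cor:quad} and Hartogs' theorem, the difference \(\Pi-\sum_j[n_j\otimes\ell_j^2]Z_j(\ell_j)\) is a smooth tensor on \(A\). Its \(\bar\p\)-derivative is the constant \(\pi\sum_j[n_j\otimes\ell_j^2]\otimes\bar\ell_j/\nu_j\). Integration over \(A\) shows that this constant is zero. So the difference is holomorphic, hence constant, and (i) follows.

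Let \(v\) be an \(H\)-unit vector and let \(Q_v\) be the orthogonal projection to \(\C v\). Insert \(v\) in the identity \(\sum_k[n_k\otimes\ell_k^2]\otimes\bar\ell_k/\nu_k=0\), once in a linear argument and once in the antilinear one. We get
\begin{equation}\label{eq:design}
\sum_k\frac{|\ell_k(v)|^2}{\nu_k}\,R_k=\frac13(\Id+Q_v).
\end{equation}

Now take \(v\) tangent to \(E_j\), and let \(a_j\) be the area of \(E_j\). The intersection number \(E_j\cdot E_k\) is the degree of the map \(E_j\to\C/\ell_k(\Lambda)\), which is \(a_j|\ell_k(v)|^2/\nu_k\). Summing over \(k\) gives \(a_j=3s_j\), where \(s_j>0\) is the number of singular points on \(E_j\). Add up the identities \(\sum_{k\sim p}R_k=2\Id\) over these points and use \eqref{eq:design}:
\[
2s_j\Id=s_jR_j+\sum_k(E_j\cdot E_k)R_k=s_jR_j+s_j(\Id+Q_v).
\]
Thus \(R_j=\Id-Q_v=P_j\), which is (ii).

Finally, suppose that all the \(\bx_k\) lie in a plane through the origin. By \eqref{eq:design} and (ii), the trace-free part of \(Q_v\) lies in this plane for every \(v\). But these trace-free parts span \(\R^3\). This proves (iii).
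\end{proof}

\section{A family of flat projective structures}\label{sec:family}

By Proposition \ref{prop:dunkl}, the four tangent lines at a singular point \(p\) satisfy Equation \eqref{eq:balanced}. Let \(\nabla^p_t\) be the corresponding family \eqref{eq:family}. The purpose of this section is to verify the hypothesis of Proposition \ref{prop:four}.

\begin{proposition}\label{prop:herm}
For all real \(t\) close to \(1\), the connection \(\nabla_t^p\) preserves a non-zero Hermitian form.
\end{proposition}

\subsection{Flatness.}
We scale \(\Pi\) in the way that the residues are scaled in \eqref{eq:family}.

\begin{lemma}\label{lem:flat}
For every \(t\in\C\), the tensor \(t\Pi\) defines a flat projective structure on \(A\setminus D\).
\end{lemma}

\begin{proof}
By Theorem \ref{thm:liouville} a tensor \(T\) is flat if and only if \(\mathcal L(T)=\mathcal Q(T)\), where \(\mathcal L\) is linear and \(\mathcal Q\) is quadratic. This holds for \(T=\Pi\), so it is enough to show that \(\mathcal L(\Pi)=0\).

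The operator \(\mathcal L\) annihilates polynomials of degree one. Consider a term \([n_j\otimes\ell_j^2]\zeta_j(\ell_j)\) in linear coordinates with \(y=\ell_j\) and \(\p_y=n_j\). Its geodesic equation is \(y''=\zeta_j(y)\,y'^2\). By \eqref{eq:L}, this term is annihilated by \(\mathcal L\) as well. The lemma follows from Proposition \ref{prop:dunkl} (i).
\end{proof}

Let \(G=\pi_1(A\setminus D)\), and let
\[
\rho_t:G\to SL(3,\C)
\]
be the monodromy of the linear system \eqref{eq:system} for \(T=t\Pi\). It is an entire function of \(t\).

\subsection{Local monodromy.}
Let \(G_p\) be the fundamental group of the complement of \(D\) in a small ball around \(p\). We map it to \(G\) by choosing a path to the base point. The class \(\mu_p\) of a circle in a general complex line through \(p\) is central in \(G_p\), and it is a meridian of \(C_p\).

Take \(p\) as the origin and put \(\Delta=\prod_{j\sim p}\ell_j\). Let \(\chi_t\) be the monodromy character of \(\Delta^{t/3}\), and let \(r_t\) be the monodromy of the parallel \(1\)-forms of \(\nabla_t^p\).

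\begin{lemma}\label{lem:char}
For \(t\neq1/2\), the restriction of \(\rho_t\) to \(G_p\) has the same character as \(\chi_t\otimes(1\oplus r_t)\). The eigenvalues of \(\rho_t(\mu_p)\) are \(e^{8\pi it/3}\), \(e^{-4\pi it/3}\), \(e^{-4\pi it/3}\).
\end{lemma}

\begin{proof}
Near \(p\), the tensor \(\Pi\) differs by a holomorphic term from the homogeneous tensor \(\Pi_p=\sum_{j\sim p}[n_j\otimes\ell_j^2]/\ell_j\). So the pull-back of \(t\Pi\) by the dilation with factor \(\delta\) tends to \(t\Pi_p\) as \(\delta\to0\). The character of the monodromy does not depend on \(\delta\), and therefore it equals that of \(t\Pi_p\).

The structure \(t\Pi_p\) is the projective class of \(\nabla_t^p\). The Euler field \(e\) satisfies \(\nabla_t^pe=(1-2t)\Id\). Hence a parallel \(1\)-form \(\eta\) has the primitive \(\eta(e)/(1-2t)\), which is homogeneous of degree \(1-2t\). Two such primitives \(y_1,y_2\) are affine coordinates, and their Jacobian is a constant multiple of \(\Delta^{-t}\). The solutions of \eqref{eq:system} are thus spanned by \(\Delta^{t/3}\), \(\Delta^{t/3}y_1\) and \(\Delta^{t/3}y_2\). Both claims follow.
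\end{proof}

At \(t=1\) we have the structure of the ball. So \(\rho_1\) takes values in the group \(SU(2,1)\) of a Hermitian matrix \(J\), and it lifts the surjection \(G\to\pi_1(Y)=\Gamma\). The kernel of this surjection is normally generated by the \(\mu_p\). In particular each \(\rho_1(\mu_p)\) is a scalar.

By Lemma \ref{lem:local} the four-punctured sphere \(C_p\cap Y\) is totally geodesic, so \(G_p\) acts as a lattice on a complex geodesic of \(\B\). It follows that \(\rho_1(G_p)\) preserves a splitting \(\C^2\oplus\C\) and is irreducible on \(\C^2\). This has two consequences. First, \(r_1\) is irreducible, by Lemma \ref{lem:char}. Second, the centralizer of \(\rho_1(G_p)\) in \(\mathfrak{sl}(3,\C)\) is spanned by the element \(\Theta_p\) that acts as \(-1\) on \(\C^2\) and as \(2\) on \(\C\).

\subsection{Rigidity.}
We compare \(\rho_t\) with its Hermitian dual.

\begin{lemma}\label{lem:real}
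For \(t\in\R\) and \(\gamma\in G\) we have \(\tr\rho_t(\gamma^{-1})=\overline{\tr\rho_t(\gamma)}\).
\end{lemma}

\begin{proof}
Put \(\rho'_t(\gamma)=J^{-1}(\rho_{\bar t}(\gamma)^*)^{-1}J\). This is an entire family of representations with \(\rho_1'=\rho_1\), and we have to show that it has the same character as \(\rho_t\). Let \(\ep=t-1\). It suffices to prove that, for every \(k\), we can conjugate \(\rho'\) by an element of \(SL(3,\C[[\ep]])\) so that \(\rho'\equiv\rho\) modulo \(\ep^k\). This holds for \(k=1\).

Suppose that it holds for some \(k\geq1\), and write
\[
\rho'(\gamma)=\big(\Id+\ep^kc(\gamma)+O(\ep^{k+1})\big)\rho(\gamma).
\]
Then \(c:G\to\mathfrak{sl}(3,\C)\) is a cocycle for \(\Ad\rho_1\). We claim that \(c(\mu_p)=0\) for every \(p\).

Write \(\rho(\mu_p)=\rho_1(\mu_p)\exp M\) and \(\rho'(\mu_p)=\rho_1(\mu_p)\exp M'\), where \(M\) and \(M'\) are power series in \(\ep\) without constant term. Then
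\[
M'-M=\ep^kc(\mu_p)+O(\ep^{k+1}).
\]
By Lemma \ref{lem:char}, both \(M\) and \(M'\) have eigenvalues \(2\kappa\ep,-\kappa\ep,-\kappa\ep\), where \(\kappa=4\pi i/3\). Since \(\mu_p\) is central in \(G_p\), the coefficients of \(\ep\) in \(M\) and \(M'\) commute with \(\rho_1(G_p)\). So both coefficients equal \(\kappa\Theta_p\), which proves the claim for \(k=1\).

Let \(k\geq2\). The cocycle identity for \(\gamma\mu_p=\mu_p\gamma\) shows that \(c(\mu_p)\) commutes with \(\rho_1(G_p)\), so it is a multiple of \(\Theta_p\). On the other hand,
\[
0=\tr M'^2-\tr M^2=2\kappa\,\ep^{k+1}\tr\big(\Theta_p\,c(\mu_p)\big)+O(\ep^{k+2}).
\]
As \(\tr\Theta_p^2\neq0\), the claim follows.

Since \(\Ad\rho_1(\mu_p)\) is trivial, the claim implies that \(c\) vanishes on the normal subgroup generated by the \(\mu_p\). So it descends to a cocycle of \(\Gamma\), and it is a coboundary by Theorem \ref{thm:GR}. Conjugating \(\rho'\) by a suitable element congruent to \(\Id\) modulo \(\ep^k\), we achieve \(\rho'\equiv\rho\) modulo \(\ep^{k+1}\).
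\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:herm}]
For real \(t\) the character \(\chi_t\) is unitary. By Lemmas \ref{lem:char} and \ref{lem:real}, \(r_t\) has the same character as its Hermitian dual. For \(t\) close to \(1\) it is irreducible, and so it is isomorphic to its Hermitian dual. Thus it preserves a non-degenerate sesquilinear form, which is unique up to scale by Schur's lemma. A multiple of this form is Hermitian. The dual Hermitian form is preserved by \(\nabla^p_t\).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Precise statement.}
Let \(\HH\) be the arrangement of affine lines in \(\C^2\) that is the preimage of \(D\).

\begin{precise}
There are affine coordinates on \(\C^2\) in which \(\HH=\HH_E\) or \(\HH=\HH_G\).
\end{precise}

We know that every intersection point of \(\HH\) lies on exactly four lines. By Propositions \ref{prop:herm} and \ref{prop:four}, their directions form a square or a regular tetrahedron in \(S^2\). Let \(\Sigma\subset S^2\) be the set of all the directions \(\bx_j\).

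\begin{lemma}\label{lem:directions}
\(\Sigma\) is the set of vertices of a regular tetrahedron or of a regular octahedron.
\end{lemma}

\begin{proof}
Two lines with different directions meet. So any two points of \(\Sigma\) belong to a square or a regular tetrahedron contained in \(\Sigma\), and their scalar product is at most \(0\). The vertices of a square or a tetrahedron add up to zero. Hence any further point of \(\Sigma\) is orthogonal to all of them.

If \(\Sigma\) contains a regular tetrahedron, there can be no further point. Otherwise \(\Sigma\) contains a square, and the only other possible points are the two poles of its great circle. One pole occurs, by Proposition \ref{prop:dunkl} (iii). It belongs to a square in \(\Sigma\), so the opposite pole occurs too.
\end{proof}

\subsection{The tetrahedron.}
The cross-ratio of a regular tetrahedron is \(\xi^{\pm1}\). So we can choose coordinates, centred at an intersection point, in which the lines of \(\HH\) are
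\[
x\in U,\qquad y\in V,\qquad x+y\in S,\qquad x+\xi y\in S'.
\]
These four subsets of \(\C\) are discrete, doubly periodic and contain \(0\). Every intersection point lies on lines of all four directions, and therefore
\[
U+V\subset S,\qquad S-U\subset V,\qquad S-V\subset U.
\]
It follows that \(U=V=S\) and that this set is a subgroup, hence a lattice. The same argument with \((\xi V,S')\) in place of \((V,S)\) gives \(U=\xi V=S'\). So \(U\) is a free \(\Z[\xi]\)-module of rank one. After a dilation \(U=\Z[\xi]\), and \(\HH=\HH_E\).

\subsection{The octahedron.}
In suitable orthonormal coordinates the lines of \(\HH\) are
\[
x\in U,\qquad y\in V,\qquad x+i^ky\in S_k\quad(k\in\Z/4),
\]
where the six sets are discrete and doubly periodic. The directions at an intersection point form one of the three squares
\[
\{x,\,y,\,x\pm y\},\qquad\{x,\,y,\,x\pm iy\},\qquad\{x\pm y,\,x\pm iy\}.
\]
Two adjacent vertices of the octahedron lie in exactly one square, and two opposite vertices lie in two. This gives the following facts.
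\begin{itemize}
\item[(a)] For \(\sigma\in S_k\), the map \(u\mapsto\sigma-u\) is a bijection from \(U\) to \(i^kV\).
\item[(b)] For \(u\in U\), the map \(\sigma\mapsto2u-\sigma\) is a bijection from \(S_k\) to \(S_{k+2}\).
\item[(c)] For \(v\in V\), the set \(U\) is the disjoint union of \(S_0-v\) and \(S_1-iv\).
\end{itemize}
Our hypotheses are unchanged by the rotations of the octahedron, which lift to unitary changes of coordinates. So whatever we prove for one direction holds for all six.

\begin{lemma}\label{lem:coset}
Each of the six sets is a coset of a lattice that is stable under multiplication by \(i\). The density of \(S_k\) is half that of \(U\).
\end{lemma}

\begin{proof}
For \(\alpha\in\Sigma\), take a linear form of unit norm that defines this direction. Let \(d_\alpha\) be the density of the set of its values on the lines of direction \(\alpha\). For the direction \(x\) this is the density of \(U\), and for \(x+i^ky\) it is twice the density of \(S_k\). By (c) and symmetry, \(2d_\alpha=d_\beta+d_\gamma\) whenever \(\alpha,\beta,\gamma\in\Sigma\) are mutually orthogonal in \(\R^3\). So all the \(d_\alpha\) are equal, which proves the second statement.

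Let \(N\) be the group generated by \(S_0-S_0\). By (a) the set \(U\) is invariant under \(N\). So \(N\) is a lattice, and \(U\) is a union of some number \(n\) of its cosets. The set \(S_0\) lies in a single coset and has half the density of \(U\), so \(n\leq2\).

Suppose that \(n=1\). By (b), \(S_0\) is invariant under \(2(U-U)=2N\). Its density is half that of \(N\), so it consists of two cosets of \(2N\). Then \(S_0-S_0\) generates a subgroup of index two in \(N\), a contradiction. So \(n=2\), and \(S_0\) is a whole coset of \(N\). By symmetry all six sets are cosets of lattices.

Finally, (a) with \(k=0\) and \(k=1\) shows that the lattice of \(U\) equals both that of \(V\) and that of \(iV\). So it is stable under \(i\), and by symmetry the same is true of the others.
\end{proof}

After a dilation, the common lattice of \(U\) and \(V\) is \(\Z[i]\). By (a) and Lemma \ref{lem:coset}, the lattice of each \(S_k\) is an ideal of index two in \(\Z[i]\), so it is \((1+i)\Z[i]\). Move the origin to a point where lines of directions \(x\) and \(x+y\) meet. Then
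\[
U=V=\Z[i],\qquad S_0=S_2=(1+i)\Z[i].
\]
The sets \(S_1\) and \(S_3\) lie in \(\Z[i]\) by (a). They do not contain \(0\), since the origin is only a quadruple point. So both equal \(1+(1+i)\Z[i]\), and \(\HH=\HH_G\). This completes the proof of Theorem 1\('\). \qed

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lattice \(\Lambda\) preserves \(\HH\), so by Theorem 1\('\) it has finite index in \(\Lambda_E\) or \(\Lambda_G\). With the origin chosen as above, we get an isogeny from \(A\) to \(\C^2/\Lambda_E\) or \(\C^2/\Lambda_G\), and \(D\) is the preimage of the standard arrangement. By Lemma \ref{lem:arr} the isogeny lifts to an unramified cover of \(Y_E\) or \(Y_G\) by \(Y\).

It remains to identify the lattices of \(Y_E\) and \(Y_G\). For \(Y_E\) this is Theorem \ref{thm:picard} (i). The surface in Theorem \ref{thm:picard} (ii) covers \(Y_E\) or \(Y_G\), by what we have just proved. It must cover \(Y_G\), because the squares of \(\C/\Z[i]\) and \(\C/\Z[\xi]\) are not isogenous. So the lattice of \(Y_G\) is commensurable with the Picard modular group of \(\Q(i)\).
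\end{proof}

\subsection{Extension to bielliptic surfaces and to arrangements.}\label{sec:extension}
Di Cerbo and Stover \cite{DCS17} have constructed ball quotients that are birational to bielliptic surfaces. These too fall into our two classes.

\begin{corollary}
Let \(\Gamma\subset PU(2,1)\) be a torsion-free lattice. Suppose that a smooth compactification of \(\B/\Gamma\) has Kodaira dimension zero and positive first Betti number. Then \(\Gamma\) is commensurable with the Picard modular group of \(\Q(\sqrt{-3})\) or of \(\Q(i)\).
\end{corollary}

\begin{proof}
The minimal model of the compactification is abelian or bielliptic. So the compactification has a finite unramified cover that is birational to an abelian surface. Apply Theorem \ref{thm:main} to the corresponding subgroup of finite index in \(\Gamma\).
\end{proof}

The last statement is a theorem of Sylvester--Gallai type in which the ball does not appear.

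\begin{corollary}
Let \(D\) be a finite union of elliptic curves on an abelian surface \(A\), at least two of which meet. Then \(D\) has a double or a triple point, unless its preimage in the universal cover of \(A\) is affinely equivalent to \(\HH_E\) or \(\HH_G\).
\end{corollary}

\begin{proof}
If all \(m_p\geq4\) then equality holds in Theorem \ref{thm:holz}. So \(D\) is the arrangement of a ball quotient, and Theorem 1\('\) applies.
\end{proof}

\appendix
\section{Appendix: background on projective structures and ball quotients.}\label{sec:app}

The results below are standard or published, and we give no proofs.

\subsection{Projective structures.}\label{sec:appproj}
A projective structure on a complex surface is locally a class of holomorphic torsion-free connections with the same unparametrized geodesics. It is flat if it has charts in which the geodesics are straight lines. A curve \(C\) has a second fundamental form, a section of \(K_C^2\otimes N_C\), which vanishes exactly when \(C\) is a geodesic.

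On an open subset of \(\C^2\), or of a complex torus, a torsion-free connection has the form \(d-S\) with \(S\) a field of symmetric bilinear maps \(\C^2\times\C^2\to\C^2\). Its projective class contains a unique connection \(d-T\) with \(T\) trace-free, namely
\[
T(a,b)=[S](a,b)=S(a,b)-\tfrac13\big(\tau(a)b+\tau(b)a\big),\qquad\tau(a)=\tr S(a,\cdot).
\]
A graph \(y(x)\) with tangent vector \(v=(1,y')\) is a geodesic if and only if
\begin{equation}\label{eq:ode}
y''=\det\big(v,S(v,v)\big)=F_0+F_1y'+F_2y'^2+F_3y'^3 .
\end{equation}
The coefficients \(F_k\) are linear functions of \(T\).

\begin{theorem}[Lie, R.~Liouville; see \cite{BDE}]\label{thm:liouville}
The structure is flat if and only if \(\mathcal L(T)=\mathcal Q(T)\). Here
\begin{equation}\label{eq:L}
\mathcal L(T)=\big(3\p_y^2F_0-2\p_x\p_yF_1+\p_x^2F_2,\ \ \p_y^2F_1-2\p_x\p_yF_2+3\p_x^2F_3\big),
\end{equation}
and the two components of \(\mathcal Q(T)\) are homogeneous quadratic polynomials in the \(F_k\) and their first derivatives. Both sides transform as tensors under linear changes of coordinates.
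\end{theorem}

Suppose that \(T\) is flat, and let \((y_1,y_2)\) be a projective chart with Jacobian \(\mathcal J\). The span of \(\mathcal J^{-1/3}\), \(\mathcal J^{-1/3}y_1\) and \(\mathcal J^{-1/3}y_2\) does not depend on the chart. It is the space of solutions of a linear system
\begin{equation}\label{eq:system}
\p_a\p_b\varphi+d\varphi\big(T(a,b)\big)=\mathcal R_T(a,b)\,\varphi,
\end{equation}
where \(\mathcal R_T\) is a universal polynomial in \(T\) and its first derivatives, see \cite{Yos}. The Wronskian of the three solutions is constant. So on an open subset of a torus the monodromy lies in \(SL(3,\C)\), and it lifts the holonomy of the projective structure.

\subsection{Ball quotients.}\label{sec:appball}
Let \(\Gamma\subset PU(2,1)\) be a torsion-free lattice and let \(Y=\B/\Gamma\). The embedding \(\B\subset\mathbb{CP}^2\) gives \(Y\) a flat projective structure. Its geodesics are the totally geodesic complex curves.

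Resolving the singularities of the toroidal compactification gives a smooth projective surface \(X\supset Y\), whose boundary \(B\) has one connected component for each cusp \cite{Hol98}. If the cusp subgroup is unipotent, the component is a smooth elliptic curve. Near each of its points there are coordinates \((z,q)\) such that \(B=\{q=0\}\) and \((z,\log q)\) is a projective chart of \(Y\). Otherwise the component is a union of rational curves. If all components are elliptic, the proportionality theorem \cite{Mum} gives
\begin{equation}\label{eq:prop}
(K_X+B)^2=3e(Y)>0 .
\end{equation}

\begin{theorem}[Weil; Garland--Raghunathan \cite{GR}]\label{thm:GR}
For every lattice \(\Gamma\subset PU(2,1)\), the cohomology \(H^1(\Gamma,\mathfrak{su}(2,1))\) of the adjoint representation is zero. Hence so is \(H^1(\Gamma,\mathfrak{sl}(3,\C))\).
\end{theorem}

\begin{theorem}[\cite{Hol04}]\label{thm:holz}
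Let \(D\) be a union of elliptic curves on an abelian surface, with \(s>0\) singular points of multiplicities \(m_p\). Then \(\sum_pm_p\leq4s\). Equality holds if and only if the complement of the strict transform of \(D\), in the blow-up at these points, is the quotient of \(\B\) by a torsion-free lattice.
\end{theorem}

\begin{theorem}[\cite{Hol86,Hol04}]\label{thm:picard}
\hfill
\begin{itemize}
\item[(i)] The lattice of Hirzebruch's surface \(Y_E\) is commensurable with the Picard modular group of \(\Q(\sqrt{-3})\).
\item[(ii)] There is a torsion-free lattice, commensurable with the Picard modular group of \(\Q(i)\), whose ball quotient is birational to the square of \(\C/\Z[i]\).
\end{itemize}
\end{theorem}

\end{document}
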